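\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\fn}{\mathfrak n}
\newcommand{\un}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Poisson statistics and sharp tails for the smallest eigenvalues\\ of the continuous Anderson Hamiltonian in $d=2,3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Anderson Hamiltonian with white noise potential on $(-L/2,L/2)^d$ for $d=2,3$. As $L\to\infty$, the smallest eigenvalues and their localisation centres converge, after an explicit centring and scaling, to a Poisson point process. Near these centres, the eigenfunctions and the noise have deterministic shapes given by the ground state of the cubic Schr\"odinger equation. This settles two conjectures of Hsu and Labb\'e, the first of which requires a corrected centring. The main step is an asymptotic equivalent for the left tail of the principal eigenvalue, uniform in $L$. It also gives the Lifshitz tail of the integrated density of states, including its prefactor.
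\end{abstract}

\tableofcontents

\section{Introduction}

Let $\xi$ be a white noise on $\R^d$, with $d\in\{2,3\}$. This article concerns the operator
\[\cH_L=-\Delta+\xi\qquad\text{on } Q_L:=(-L/2,L/2)^d,\]
with Dirichlet boundary conditions. It is defined as the limit of $-\Delta+\xi_\eps+c_\eps+c'_\eps$ as $\eps\downarrow0$. Here $\xi_\eps=\xi*\varrho_\eps$ and $\varrho_\eps=\eps^{-d}\varrho(\cdot/\eps)$, where $\varrho$ is smooth, even, supported in the unit ball and of integral one. We use the constants of \cite[App.~A]{HL}. Thus, if $G$ is the Green's function of $1-\Delta$,
\begin{equation}\label{eq:const}
c_\eps=\int G\,\varrho_\eps^{*2},\qquad
c'_\eps=\begin{cases}0&(d=2),\\ \mathfrak c\log\eps^{-1}+\mathfrak c'+o(1)&(d=3).\end{cases}
\end{equation}
The values of $\mathfrak c$ and $\mathfrak c'$ play no role below. Constructions of the operator, for various boundary conditions, can be found in \cite{AC,GUZ,Lab,CvZ,MvZ,MO}. We write $\lambda_{1,L}\le\lambda_{2,L}\le\dots$ for its eigenvalues and $\varphi_{n,L}$ for its normalised eigenfunctions, extended by zero. We let $U_{n,L}$ be a point where $|\varphi_{n,L}|$ is maximal.

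Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$. Writing $\|\cdot\|$ for the $L^2$ norm, set
\[\rho:=\tfrac12\|Q\|_{L^4}^4,\qquad \nu:=\|\partial_1(Q^2)\|^2,\qquad \psi_*:=Q/\|Q\|.\]
Chouk and van Zuijlen \cite{CvZ} for $d=2$, and Hsu and Labb\'e \cite{HL} for $d\le3$, proved that $\lambda_{n,L}\sim-(\frac d\rho\log L)^{1/(2-d/2)}$. The corresponding estimate $\log\mathbf N(-x)\sim-\rho x^{2-d/2}$ for the integrated density of states $\mathbf N$ is due to Matsuda \cite{Mat} and to Matsuda and van Zuijlen \cite{MvZ}.

Hsu and Labb\'e also conjectured Poisson fluctuations for the eigenvalues, and limiting shapes for the eigenfunctions and the noise \cite[Conj.~1.1 and 1.2]{HL}. Such results are known in dimension one \cite{McK,DL} and for several lattice models, for instance \cite{BK,CLvZ}. To our knowledge, both conjectures have remained open for $d=2,3$.

Our centring involves the positive Hilbert--Schmidt operator $T:=Q(1-\Delta)^{-1}Q$ on $L^2(\R^d)$. As recalled in Subsection~\ref{sec:var}, its eigenvalues satisfy
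\begin{equation}\label{eq:mu}
\mu_0=1,\qquad \mu_1=\dots=\mu_d=\tfrac13>\mu_{d+1}\ge\mu_{d+2}\ge\dots>0.
\end{equation}
Define
\begin{equation}\label{eq:K}
K_d:=\frac{e^{-1-d/3}}{\sqrt{4\pi\rho}}\Big(\frac{\nu}{2\pi}\Big)^{d/2}\prod_{j>d}\Big(\frac{1-\mu_j}{1-3\mu_j}\Big)^{1/2}e^{-\mu_j}.
\end{equation}
The product converges because its factors are $1+O(\mu_j^2)$. Set
\[
\fn(x):=\begin{cases}K_2\,x^{\frac32-\frac{\rho}{4\pi}}\,e^{-\rho x}&(d=2),\\[2pt]
K_3\,e^{-\frac{\rho}{8\pi}}\,x^{2}\,e^{-\rho\sqrt x}&(d=3).\end{cases}
\]
For large $L$, let $a_L$ be the largest solution of $L^d\fn(a_L)=1$, and put $b_L:=\big(\rho(2-\frac d2)a_L^{1-d/2}\big)^{-1}$. Explicitly,
\begin{align*}
\rho\,a_L&=2\log L+\Big(\frac32-\frac\rho{4\pi}\Big)\log\frac{2\log L}{\rho}+\log K_2+o(1)&&(d=2),\\
\rho\sqrt{a_L}&=3\log L+4\log\frac{3\log L}{\rho}+\log K_3-\frac\rho{8\pi}+o(1)&&(d=3).
\end{align*}

\begin{theorem}\label{thm:main}
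Let $d\in\{2,3\}$ and $n\ge1$. The following hold as $L\to\infty$.
\begin{enumerate}
\item The vector $\big(\frac{\lambda_{j,L}+a_L}{b_L},\frac{U_{j,L}}L\big)_{j\le n}$ converges in law to the $n$ points with smallest first coordinate of a Poisson point process on $\R\times Q_1$ of intensity $e^t\,dt\,du$. In particular, $-(\lambda_{1,L}+a_L)/b_L$ has a standard Gumbel limit.
\item In probability,
\[a_L^{-d/4}|\varphi_{n,L}|\Big(U_{n,L}+\frac{\cdot}{\sqrt{a_L}}\Big)\to\psi_*,\qquad \frac1{a_L}\,\xi\Big(U_{n,L}+\frac{\cdot}{\sqrt{a_L}}\Big)\to-Q^2.\]
The first limit holds in $L^2\cap L^\infty(\R^d)$ and the second in $\mathcal S'(\R^d)$.
\item Almost surely, $\displaystyle\limsup_{L\to\infty}\frac{|\lambda_{n,L}+a_L|}{b_L\log\log L}\le1$, with equality if $n=1$.
\end{enumerate}
\end{theorem}

Item 2 proves \cite[Conj.~1.2]{HL}. Item 1 proves \cite[Conj.~1.1]{HL} with the predicted scale and limit, but with a different centring. The centring $\tilde a_L$ proposed there corresponds to $x^{d/2}e^{-\rho x^{2-d/2}}$ in place of $\fn(x)$. The ratio $(a_L-\tilde a_L)/b_L$ is equivalent to $\log\log L$ for $d=3$, and to $(\frac12-\frac\rho{4\pi})\log\log L$ for $d=2$. The last coefficient is not zero. Indeed, in the plane $\|Q\|^2=\|\nabla Q\|^2=\rho$, and the sharp $W^{1,1}$ Sobolev inequality gives $2\rho\le\frac1{4\pi}\|2Q\nabla Q\|_{L^1}^2<\rho^2/\pi$. The conjecture therefore fails with its original centring in both dimensions.

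Theorem~\ref{thm:main} rests on the following sharp form of the tail estimate \cite[Thm.~2]{HL} for the principal eigenvalue.

\begin{theorem}\label{thm:tail}
Let $d\in\{2,3\}$. As $x\to\infty$, uniformly over $L\ge1$,
\[\E\,\#\{n:\lambda_{n,L}\le-x\}\sim L^d\fn(x),\qquad -\log\P(\lambda_{1,L}>-x)\sim L^d\fn(x).\]
\end{theorem}

At its continuity points, $\mathbf N$ is the limit of the expected counting function divided by $L^d$. Hence
\[\mathbf N(-x)\sim\fn(x),\qquad x\to\infty.\]
Formulas of this type were predicted by the instanton calculations of Cardy \cite{Car} and of Br\'ezin and Parisi \cite{BP}. The constant \eqref{eq:K} can be checked against dimension one, where $\rho=\frac83$, $\nu=\frac{64}{15}$ and $\mu_j=\frac2{(j+1)(j+2)}$. The factors $e^{-1-d/3}$ and $e^{-\mu_j}$ come from the renormalisation and must then be omitted. The product equals $\sqrt5$, and \eqref{eq:K} gives the known constant $1/\pi$ of \cite{McK}.

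After scaling, Theorem~\ref{thm:tail} calls for a Laplace method with small noise, in the spirit of \cite{BA,FK}. Here the domain grows and the minimisers form a non-compact manifold. We use regularity structures only for typical realisations of the noise, to construct a function $w$, uniformly close to one, which solves $(\cH+1)w=1$. Conjugation by $w$ turns the operator into a divergence form operator with bounded coefficients. This is the landscape transform of \cite{ADJMF}, and it is related to the exponential transforms of \cite{GUZ,MvZ,MO}. Atypical realisations are then handled by Gaussian isoperimetry, which writes them as a typical one plus an $L^2$ function. Translations are removed by a rigorous version of the collective coordinates of the physics literature.

Section~\ref{sec:proofs} states two propositions about small noise and deduces the theorems from them. Section~\ref{sec:RS} proves these propositions. The appendices contain two computations with the renormalisation constants.

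\section{Proofs of the main theorems}\label{sec:proofs}

A \emph{box} is an open cube of side at least one. We write $f^y=f(\cdot-y)$ and $\|v\|_{H^1}^2=\|v\|^2+\|\nabla v\|^2$. We set $V:=-Q^2$, so that $\|V\|^2=2\rho$. The constant $C$ may change from line to line.

\subsection{Basic properties of the operator}

For $g>0$ let $C_\eps(g):=g^2c_\eps+g^4c'_\eps$. We use the following facts from \cite{Lab} and \cite[Prop.~2.1 and 2.3]{HL}. The Dirichlet operator $-\Delta+g\xi_\eps+C_\eps(g)$ on a box $B$ converges in probability to an operator $\cH(B,g\xi)$, in the norm resolvent sense and together with its eigenvalues. Along a suitable sequence of values of $\eps$, the convergence is almost sure and simultaneous for all boxes. The eigenvalues $\lambda_n(B,g\xi)$ are non-increasing in $B$. If $B$ contains $n$ disjoint boxes, then $\lambda_n(B,g\xi)$ is at most the largest of their principal eigenvalues. Finally, the operator depends only on the noise in $B$, and its law is translation invariant.

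We realise $\xi$ as the identity on $\mathcal S'(\R^d)$. Given $g$, we fix a sequence as above, which we may thin out, and all limits $\eps\downarrow0$ are taken along it. We define $\cH(B,g\omega)$ for \emph{every} $\omega\in\mathcal S'$ at which the limit exists.

\begin{lemma}[Scaling. See Appendix~\ref{app:scale}]\label{lem:scale}
For large $x$ there is $\beta\sim x^{-1/2}$ such that the following holds with $g:=\beta^{2-d/2}$. After dilating space by $1/\beta$, the noise $\beta^2\xi(\beta\,\cdot)$ and the operators $\beta^2(\cH(B,\xi)+x)$ have the joint law of $g\xi$ and $\cH(B/\beta,g\xi)+1$. Moreover,
\[\fn(x)\sim\beta^{-d}K_d\,g^{1-d}e^{-\rho/g^2}.\]
\end{lemma}

Let $\cN(B,\lambda):=\#\{n:\lambda_n(B,\xi)\le\lambda\}$. The next lemma is the counting version of \cite[Prop.~2.5]{HL}, which goes back to \cite{GK}.

\begin{lemma}[Sub-boxes]\label{lem:boxes}
Divide $Q_L$ into $m^d$ disjoint boxes $B_k$ of side $\ell=L/m$. For $1\le r<\ell/2$, let $B_k^+$ be the concentric boxes of side $\ell+2r$. Almost surely, for all $\lambda$,
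\[\sum_k\cN(B_k,\lambda)\le\cN(Q_L,\lambda)\le\sum_k\cN(B_k^+,\lambda+Cr^{-2}).\]
\end{lemma}

\begin{proof}
Both bounds are inequalities between ordered eigenvalues, so it suffices to prove them for smooth potentials. The first is Dirichlet bracketing. For the second, take smooth functions $\eta_k$ supported in $B_k^+$ such that $\sum\eta_k^2=1$ and $\sum|\nabla\eta_k|^2\le Cr^{-2}$ on $Q_L$. The map $u\mapsto(\eta_ku)_k$ is an $L^2$ isometry, and it increases the total energy by $\sum_k\int|\nabla\eta_k|^2u^2$. The min-max principle concludes the proof.
\end{proof}

\subsection{Two estimates for small noise}

For small $g$ put
\[\theta:=g^{-1/20},\qquad M:=\lceil g^{-12}\rceil.\]
For $w\in L^\infty$ and $h\in L^2+L^\infty$, consider the bounded quadratic form
\[\cE_{w,h}(v):=\int_{\R^d}\big(w^2|\nabla v|^2+wv^2+hw^2v^2\big),\qquad v\in H^1(\R^d).\]
For a Schwartz function $\zeta$, let $\|\zeta\|_*:=\sup_z\max_{|\alpha|\le2}(1+|z|)^{d+2}|\partial^\alpha\zeta(z)|$.

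\begin{proposition}[See Subsection~\ref{sec:w}]\label{prop:good}
For all small $g$ there is a compact set $\cG\subset\mathcal S'$, with $\P(\cG)\ge\frac12$, such that every $\omega\in\cG$ has the following properties.
\begin{enumerate}
\item There are smooth functions $w_\eps$ which solve $(1-\Delta+g\omega_\eps+C_\eps(g))w_\eps=1$ on $Q_{M/2}$. They converge uniformly on $\R^d$ to a function $w$ with $\|w-1\|_\infty\le2g\theta$.
\item For every $h\in L^2(\R^d)$ and every box $B\subset Q_{M/2}$, the operator $\cH(B,g\omega+h)$ is defined. The quadratic form of $\cH(B,g\omega+h)+1$ is $wv\mapsto\cE_{w,h}(v)$, for $v\in H^1_0(B)$.
\item We have $|\ip{\omega,\zeta^z}|\le\theta\|\zeta\|_*$ for all $z\in Q_M$ and all Schwartz functions $\zeta$.
\end{enumerate}
\end{proposition}

Let $\mathsf r:=\min\{\|h\|:g\xi-h\in g\cG\}$. Since $\P(\cG)\ge\frac12$, the Gaussian isoperimetric inequality \cite{Bor} gives
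\begin{equation}\label{eq:borell}
\P(\mathsf r>r)\le e^{-r^2/(2g^2)},\qquad r\ge0.
\end{equation}

\begin{proposition}[See Subsection~\ref{sec:laplace}]\label{prop:sharp}
As $g\downarrow0$, uniformly over $g^{-1/2}\le R\le g^{-11}$,
\[\E\,\#\{n:\lambda_n(Q_R,g\xi)\le-1\}\sim\P\big(\lambda_1(Q_R,g\xi)\le-1\big)\sim R^dK_d\,g^{1-d}e^{-\rho/g^2}.\]
\end{proposition}

\subsection{Properties of the variational problem}\label{sec:var}

The following facts are classical, see \cite{Lio,Wei,Kwo} and the notes \cite{Fra}.
\begin{itemize}
\item The function $Q$ is smooth and strictly decreasing in $|z|$. It is $O(e^{-|z|})$, as are all its derivatives.
\item The inequality $\sqrt{2\rho}\,\|v\|_{L^4}^2\le\|v\|_{H^1}^2$ holds, and its optimisers are the multiples of the translates of $Q$. Normalised optimising sequences are relatively compact in $H^1$ up to translations.
\item The operator $1-\Delta-3Q^2$ has exactly one negative eigenvalue, which is simple. Its kernel is spanned by $\partial_1Q,\dots,\partial_dQ$.
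\end{itemize}
We have $TQ^2=Q^2$, so the last fact and the Birman--Schwinger principle give \eqref{eq:mu}. Let $(e_j)_{j\ge0}$ be an orthonormal eigenbasis of $T$ with
\[e_0=Q^2/\sqrt{2\rho},\qquad e_i=\partial_i(Q^2)/\sqrt\nu\quad(1\le i\le d).\]
All the $e_j$ are Schwartz functions. The functions $v_j:=\mu_j^{-1/2}G*(Qe_j)$ form an orthonormal basis of $H^1$. They satisfy $v_0=Q/\sqrt{2\rho}$ and $Qv_j=\sqrt{\mu_j}\,e_j$, and
\begin{equation}\label{eq:diag}
\cE_{1,V}(v)=\sum_{j\ge1}(1-\mu_j)\ip{v,v_j}_{H^1}^2.
\end{equation}

\begin{lemma}[Stability]\label{lem:stab}
For every small $\eta>0$ there is $c=c(\eta)\in(0,\eta)$ with the following property. Suppose that $\|w-1\|_\infty\le c$, that $\|h\|^2\le2\rho+2c$, and that $\cE_{w,h}(v)\le c\|v\|_{H^1}^2$ for some $v\ne0$. Then, for some $y\in\R^d$ and some choice of sign,
\[\|h-V^y\|\le\eta,\qquad \big\|v/\|v\|\pm\psi_*^y\big\|\le\eta.\]
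Moreover, $\cE_{w,h}$ is positive definite on a hyperplane of $H^1$. If $v\in H^1_0(B)$ for a box $B$, then $y\in B$.
\end{lemma}

\begin{proof}
Take a sequence of such triples $(w,h,v)$ with $c\to0$ and $\|v\|_{H^1}=1$. Then
\[1-o(1)\le-\ip{h,v^2}\le\|h\|\,\|v\|_{L^4}^2\le\|h\|/\sqrt{2\rho}\le1+o(1).\]
Thus the sequence $v$ is optimising. After translation and extraction, $v\to\pm v_0$ in $H^1$. It follows that $\ip{h,V}\to2\rho$ and $\|h\|^2\to2\rho$, so $h\to V$. This proves the two bounds. The form $\cE_{w,h}$ is then within $C\eta$ of $\cE_{1,V^y}$, and \eqref{eq:diag} provides the hyperplane. If $y\notin B$, at least half of the mass of $(\psi_*^y)^2$ lies outside $B$, which proves the last assertion.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:tail}}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
If $1\le L\le2x^2$, then $R=L/\beta$ lies in $[g^{-1/2},g^{-11}]$. Lemma~\ref{lem:scale} and Proposition~\ref{prop:sharp} give
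\begin{equation}\label{eq:small}
\E\,\cN(Q_L,-x)\sim\P(\lambda_{1,L}\le-x)\sim L^d\fn(x),
\end{equation}
uniformly in this range. The right-hand side tends to zero, so both claims follow.

If $L>2x^2$, apply Lemma~\ref{lem:boxes} with $m=\lceil L/x^2\rceil$ and $r=x$. We have $\ell+2r\sim\ell$ and $\fn(x-Cx^{-2})\sim\fn(x)$. Taking expectations and applying \eqref{eq:small} to each sub-box proves the first claim. By independence,
\[\P(\lambda_{1,L}>-x)\le\big(1-(1+o(1))\ell^d\fn(x)\big)^{m^d}.\]
For the opposite bound, consider the events $\{\lambda_1(B_k^+,\xi)\le-x+Cx^{-2}\}$. Each has probability $p\sim\ell^d\fn(x)\to0$, and is independent of the family formed by all but at most $3^d$ of them. The Lov\'asz local lemma \cite[Lemma~5.1.1]{AS} states that if $p\le y(1-y)^{3^d}$, then none of them occurs with probability at least $(1-y)^{m^d}$. We can take $y\sim p$. When none of them occurs we have $\lambda_{1,L}>-x$, and the proof is complete.
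\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The definitions give
\begin{equation}\label{eq:shift}
L^d\fn(a_L-tb_L)\sim e^t,\qquad\text{uniformly over }|t|\le2\log\log L.
\end{equation}

\emph{Eigenvalues.} Divide $Q_L$ into boxes $B_k$, with centres $z_k$, taking $m=\lceil L/a_L^2\rceil$. The variables $\lambda_1(B_k,\xi)$ are i.i.d., and $m^d\,\P(\lambda_1(B_k,\xi)\le-a_L+tb_L)\to e^t$ by \eqref{eq:small}. Let $\tilde\lambda_1\le\tilde\lambda_2\le\dots$ be their ordered values and $k_1,k_2,\dots$ the corresponding indices. By the classical Poisson limit theorem, item 1 holds for the pairs $\big((\tilde\lambda_j+a_L)/b_L,\,z_{k_j}/L\big)$.

For fixed $t$, the difference
\[\cN(Q_L,-a_L+tb_L)-\#\{j:\tilde\lambda_j\le-a_L+tb_L\}\]
is a non-negative integer. Its expectation tends to zero by Theorem~\ref{thm:tail}, so it vanishes with high probability. Applying this on finer and finer finite grids of values of $t$, we obtain
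\begin{equation}\label{eq:close}
0\le\tilde\lambda_n-\lambda_{n,L}=o_\P(b_L).
\end{equation}
Item 1 will follow once we know that $U_{n,L}$ is close to $B_{k_n}$.

\emph{Comparison of eigenfunctions.} Let $\phi_n$ be a normalised ground state on $B_{k_n}$, obtained as a limit point of regularised ground states and extended by zero. Its $\cH_L$-energy is at most $\tilde\lambda_n$. Indeed, the corresponding identity holds for $\eps>0$, and energies are lower semicontinuous under resolvent convergence. By \eqref{eq:close},
\[\sum_{j\ge1}(\lambda_{j,L}-\lambda_{n,L})\ip{\phi_n,\varphi_{j,L}}^2\le o_\P(b_L).\]
We claim that $\|\phi_n-\varphi_{n,L}\|\to0$ in probability, for a suitable choice of sign. Assume this for the indices $j<n$. Since $\phi_n\perp\phi_j$, we have $\ip{\phi_n,\varphi_{j,L}}=o_\P(1)$ for $j<n$, so these indices contribute $o_\P(b_L)$ to the sum. The gap $(\lambda_{n+1,L}-\lambda_{n,L})/b_L$ has a strictly positive limit in law. Therefore $\sum_{j>n}\ip{\phi_n,\varphi_{j,L}}^2\to0$, and the claim follows by induction. Note also that $\lambda_{n,L}$ is simple with high probability.

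\emph{Shapes.} We apply Lemma~\ref{lem:scale} with $x=a_L$. In this step, boxes, points and normalised functions are the dilated ones, and we keep their names. Fix a small $\eta>0$ and let $c=c(\eta)$. The number of boxes is at most $L^d=e^{(\rho+o(1))/g^2}$. By \eqref{eq:borell}, with high probability we can therefore write, for all $k$ simultaneously,
\[g\xi=g\omega_k+h_k,\qquad \|h_k\|^2\le2\rho+2c,\]
where $\omega_k$ belongs to the translate of $\cG$ by $z_k$. Let $w_k$ be the associated function.

The rescaled value of $\tilde\lambda_n$ is $-1+O_\P(g^2)$. Lemma~\ref{lem:stab} thus applies to $v=\phi_n/w_{k_n}$. With high probability it gives a point $y\in B_{k_n}$ such that, up to a sign,
\begin{equation}\label{eq:shape}
\|h_{k_n}-V^y\|\le\eta,\qquad \|\varphi_{n,L}-\psi_*^y\|\le2\eta.
\end{equation}

To obtain a uniform bound, take any $k$ and any $z\in\bar B_k$. Divide the $n$-th regularised eigenfunction on $Q_{L/\beta}$, with eigenvalue $\lambda_\eps$, by $w_{k,\eps}$. The quotient $v$ vanishes on $\partial Q_{L/\beta}$, and within distance $2$ of $z$ it solves
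\[-\operatorname{div}(w_{k,\eps}^2\nabla v)+\big(w_{k,\eps}+(h_k*\varrho_\eps-\lambda_\eps-1)w_{k,\eps}^2\big)v=0.\]
The leading coefficient lies in $[\frac14,4]$, and the zero order coefficient is bounded in $L^2$ on this region. Since $2>d/2$, the De Giorgi--Nash--Moser estimates up to the boundary \cite{Sta} apply. They bound a H\"older norm of $v$ on the unit ball around $z$ by a constant independent of $L$, $k$, $z$ and $\eps$. The bound passes to the limit $\varphi_{n,L}/w_k$.

We interpolate between this bound and \eqref{eq:shape}, and use $\|w_k-1\|_\infty\le2g\theta$. This gives $\|\varphi_{n,L}-\psi_*^y\|_\infty\le C\eta^\alpha$ for some fixed $\alpha>0$. Outside $Q_{L/\beta}$, the interpolation is applied to $\psi_*^y$ alone. As $\psi_*$ is strictly decreasing in $|z|$, the distance $|U_{n,L}-y|$ is bounded by a quantity which vanishes with $\eta$. Finally, Proposition~\ref{prop:good}(3) yields
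\[|\ip{g\xi,\zeta^{U_{n,L}}}-\ip{V,\zeta}|\le C\big(g\theta+\eta+|U_{n,L}-y|\big)\|\zeta\|_*.\]
Since $\eta$ is arbitrary and $\beta\sqrt{a_L}\to1$, items 1 and 2 follow.

\emph{Almost sure bounds.} Let $\eta\in(0,1)$. By Theorem~\ref{thm:tail} and \eqref{eq:shift}, for large $L$,
\begin{align*}
\P\big(\lambda_{1,L}\le-a_L-(1+\eta)b_L\log\log L\big)&\le2(\log L)^{-1-\eta},\\
\P\big(\lambda_{n,L}>-a_L+\eta\,b_L\log\log L\big)&\le n\exp\big(-(\log L)^\eta/(2n^d)\big).
\end{align*}
The second line uses $n$ disjoint boxes of side $L/n$. Both bounds are summable along $L=2^i$. The eigenvalues are monotone in $L$, and $a_{2L}-a_L=O(b_L)$. The Borel--Cantelli lemma therefore gives the inequality in item 3.

For the equality, choose a box of side $2^{i-2}$ in each shell $Q_{2^i}\setminus Q_{2^{i-1}}$. With $L=2^i$, its principal eigenvalue is below $-a_L-(1-\eta)b_L\log\log L$ with probability at least $i^{\eta-1}/C$. These events are independent, so infinitely many of them occur.
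\end{proof}

\section{Regularity structures and the sharp small noise estimate}\label{sec:RS}

\subsection{Proof of Proposition \ref{prop:good}}\label{sec:w}

We use the regularity structure described in \cite[Sec.~3.1]{HL}, with $|\Xi|=-\frac d2-\kappa$ for a small $\kappa>0$, and we fix $\gamma\in(\frac32+\kappa,2-4\kappa)$. Solutions take values in the span of the set $\mathcal U$ consisting of $\un$, $\cI(\Xi)$ and $X_i$, and, if $d=3$, also of $\cI(\Xi\cI(\Xi))$, $\cI(\Xi\cI(\Xi\cI(\Xi)))$ and $\cI(\Xi X_i)$. We split $G=P_++P_-$, where $P_+$ is compactly supported and $P_-$ is smooth with exponentially decaying derivatives. We need two facts about the renormalised models $Z_\eps=(\Pi^\eps,\Gamma^\eps)$ built from $\xi_\eps$ and $P_+$, see \cite{HP}, \cite[Sec.~4]{Lab} and \cite[App.~A]{HL}.
\begin{enumerate}
\item[(R1)] They converge in probability to a stationary model, whose norm on a unit box has moments of all orders.
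\item[(R2)] The value $(\Pi^\eps_z\tau)(z)$ is $\xi_\eps(z)$ for $\tau=\Xi$, is $-c_\eps$ for $\tau=\Xi\cI(\Xi)$, and is $-c'_\eps$ for $\tau=\Xi\cI(\Xi\cI(\Xi\cI(\Xi)))$. It is zero for the other symbols of $\Xi\,\mathcal U$.
\end{enumerate}

Let $\xi^M$ be the $M\Z^d$-periodic extension of the restriction of $\xi$ to $Q_M$. The model on a unit box depends only on the noise in a fixed neighbourhood of that box. For large $M$, the field $\xi^M$ is a white noise on every such neighbourhood. By (R1), the models $Z_\eps^M$ built from $\xi^M_\eps$ therefore converge to a periodic model $Z^M$, almost surely after thinning our sequence. Its norm on $\R^d$ satisfies $\E\|Z^M\|^p\le C_pM^d$ for every $p$.

Let $\mathcal R$ be the reconstruction operator and $\mathcal P$ the abstract convolution with $G$, so that $\mathcal R\mathcal PF=G*\mathcal RF$. Multiplication by $\Xi$ maps $\mathcal D^\gamma$ to $\mathcal D^{\gamma-d/2-\kappa}$, and $\gamma-\frac d2-\kappa>0$. By the reconstruction theorem and the Schauder estimate \cite[Thm.~3.10 and 5.12]{Hai}, the map $\mathbf TW:=\mathcal P(\Xi W)$ is bounded on the periodic elements of $\mathcal D^\gamma$ with values in the span of $\mathcal U$. It depends continuously on the model, and its norm is bounded by a polynomial in the norm of the model. This polynomial does not depend on $M$, because the estimates for $P_+$ are local and $P_-$ decays exponentially.

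Since $M$ is of polynomial size in $\theta$, we have $\|\mathbf T\|\le\theta$ with probability tending to one. On this event, $W:=\sum_{n\ge0}(-g\mathbf T)^n\un$ solves $W=\un-g\mathbf TW$. Its reconstruction is its coefficient on $\un$, namely
\begin{equation}\label{eq:series}
w=1+\sum_{n\ge1}g^nw^{(n)},\qquad \|w^{(n)}\|_\infty\le\theta^n.
\end{equation}
The same construction with $Z^M_\eps$ gives functions $w_\eps$ and $w^{(n)}_\eps$, which converge uniformly to $w$ and $w^{(n)}$.

For $\eps>0$, the fixed point equation forces the coefficients of $\cI(\Xi)$ and, if $d=3$, of $\cI(\Xi\cI(\Xi\cI(\Xi)))$ to be $-gw_\eps$ and $-g^3w_\eps$. For a smooth model, $\mathcal RF(z)=(\Pi^\eps_zF(z))(z)$. Hence (R2) gives $g\mathcal R(\Xi W_\eps)=(g\xi^M_\eps+C_\eps(g))w_\eps$, that is,
\[(1-\Delta+g\xi^M_\eps+C_\eps(g))w_\eps=1\qquad\text{on }\R^d.\]
As $\xi^M_\eps=\xi_\eps$ on $Q_{M/2}$, item 1 follows. An integration by parts now shows that
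\begin{equation}\label{eq:transform}
\cE_{1,\,g\xi^M_\eps+C_\eps(g)+h}(w_\eps v)=\cE_{w_\eps,h}(v),\qquad v\in H^1,\ h\in L^2.
\end{equation}
For every $h\in L^2$ we have $h*\varrho_\eps\to h$ in $L^2$. Thus $\cE_{w_\eps,h*\varrho_\eps}\to\cE_{w,h}$ in norm, as bounded forms on $H^1_0(B)$. These forms become uniformly coercive after adding a large multiple of $\int w_\eps^2v^2$. This gives norm resolvent convergence, and proves item 2.

For item 3, take a smooth partition of unity $(\chi_0^j)_{j\in\Z^d}$ with $\chi_0$ compactly supported. The variables $\|\chi_0^j\xi\|_{H^{-2}}$ are identically distributed and have all moments. With probability tending to one, they are bounded by $\sqrt\theta\,(1+\operatorname{dist}(j,Q_M))$ for all $j$. Summing over $j$ gives item 3. All the required properties hold on an event of probability tending to one, and we take for $\cG$ a compact subset of this event of probability at least $\frac12$. \qed

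\subsection{Expansion around the optimal potential}

We first describe by a scalar function whether $\cE_{w,V+h}$ is positive definite. Set
\[S(w,h):=\inf\big\{\cE_{w,V+h}(v):v\in H^1(\R^d),\ \ip{wv,Q^3}=2\rho\big\},\]
and let $\varpi:=\|w-1\|_\infty+\|h\|_{L^2+L^\infty}$. We also introduce
\begin{equation}\label{eq:A}
A:=\sum_{j\ge1}\frac{\mu_j}{1-\mu_j}\,e_j\otimes e_j=T+T\Lambda T.
\end{equation}
Here $\Lambda$ is the bounded operator with $\Lambda e_0=-e_0$ and $\Lambda e_j=(1-\mu_j)^{-1}e_j$ for $j\ge1$. The second expression defines $Ah$ and $\ip{h,Ah}$ for all $h\in L^2+L^\infty$.

\begin{lemma}\label{lem:S}
The function $S$ is analytic near $(1,0)$. For $\varpi$ small enough, the following hold.
\begin{enumerate}
\item $S(1,h)=\ip{h,Q^2}-\ip{h,Ah}+O(\|h\|_{L^2+L^\infty}^3)$.
\item If $\cE_{w,V+h}(v)\le0$ for some $v\ne0$, then $S(w,h)\le0$.
\item If $r$ is large and $S(w,h)\le-Cr^{-2}(\varpi^2+e^{-r})$, then there is such a $v$ supported in $\{|z|\le2r\}$.
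\end{enumerate}
\end{lemma}

\begin{proof}
Write $\cE=\cE_{w,V+h}$ and $l=wQ^3$. Since $\ip{v,Q^3}=\sqrt{2\rho}\,\ip{v,v_0}_{H^1}$, identity \eqref{eq:diag} shows that the form $\cE(v)+\ip{v,l}^2/(2\rho)$ is coercive when $\varpi=0$, hence also when $\varpi$ is small. Let $E:H^1\to H^{-1}$ be its operator. The minimiser which defines $S$ is $v_*=2\rho\,E^{-1}l/\ip{l,E^{-1}l}$. It is analytic in $(w,h)$, and so is $S$. In particular, $\|v_*-Q\|_{H^1}\le C\varpi$.

For item 1, write $v=Q+\sum_{j\ge1}t_jv_j$. Then
\[\cE_{1,V+h}(v)=\ip{h,Q^2}+\sum_{j\ge1}\big((1-\mu_j)t_j^2+2t_j\sqrt{\mu_j}\,\ip{h,e_j}\big)+O\Big(\|h\|_{L^2+L^\infty}\sum_jt_j^2\Big),\]
and we minimise over $(t_j)$. For item 2, coercivity forces $\ip{v,l}\ne0$, so a multiple of $v$ is admissible.

For item 3, let $\eta$ be a cutoff equal to one on $\{|z|\le r\}$, supported in $\{|z|\le2r\}$, with $|\nabla\eta|\le C/r$. The Euler--Lagrange equation reads $\cE(v_*,v)=S\,\ip{v,l}/(2\rho)$. Therefore
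\[\cE(\eta v_*)=\cE(v_*,\eta^2v_*)+\int w^2|\nabla\eta|^2v_*^2\le\frac{\ip{\eta^2v_*,l}}{2\rho}\,S+Cr^{-2}(\varpi^2+e^{-r}).\]
The coefficient of $S$ is at least $\frac12$ when $r$ is large.
\end{proof}

Let $N_j:=\ip{\xi,e_j}$. These are independent standard Gaussian variables. The series
\[q(\xi):=-1+\sum_{j\ge1}\Big(\frac{\mu_j}{1-\mu_j}N_j^2-\mu_j\Big),\qquad A\xi:=\sum_{j\ge1}\frac{\mu_j}{1-\mu_j}N_je_j\]
converge almost surely, the second in $L^2(\R^d)$. If they converge at $\omega$, then for all $f\in L^2$
\begin{equation}\label{eq:qshift}
q(\omega+f)=q(\omega)+2\ip{A\omega,f}+\ip{f,Af}.
\end{equation}

\begin{lemma}\label{lem:exp}
There is $\delta_0>0$ such that $\cG$ can be chosen with the following further properties. For $\omega\in\cG$ we have $|q(\omega)|+\|A\omega\|\le\theta$. For all $f\in L^2$ with $g\|f\|\le\delta_0$,
\begin{equation}\label{eq:exp}
\big|S(w,gf)-g\ip{\omega+f,Q^2}+g^2q(\omega+f)\big|\le Cg^3(\theta+\|f\|)^3.
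\end{equation}
\end{lemma}

\begin{proof}
The first bound holds with probability tending to one. Insert \eqref{eq:series} into the Taylor expansion of $S$ at $(1,0)$. For small $h\in L^2$ this gives
\begin{equation}\label{eq:taylor}
S(w,h)=gS_1+\ip{h,Q^2}-g^2S_2-2g\ip{S_3,h}-\ip{h,Ah}+O\big((g\theta+\|h\|)^3\big).
\end{equation}
Here $(S_1,S_2,S_3)\in\R\times\R\times L^2$ is a fixed continuous function of $(w^{(1)},w^{(2)})\in L^\infty\times L^\infty$. It is thus the limit of the triples $(S_1^\eps,S_2^\eps,S_3^\eps)$ associated with $(w_\eps^{(1)},w_\eps^{(2)})$.

To identify the latter, keep $\eps$ and $M$ fixed and regard $g$ as a free small parameter. By \eqref{eq:transform},
\[S(w_\eps,h)=S\big(1,h+g\xi^M_\eps+C_\eps(g)\big).\]
We compare the second order Taylor polynomials in $(g,h)$ of both sides, using Lemma~\ref{lem:S}(1), and find
\[S_1^\eps=\ip{\xi^M_\eps,Q^2},\qquad S_2^\eps=\ip{\xi^M_\eps,A\xi^M_\eps}-c_\eps\|Q\|^2,\qquad S_3^\eps=A\xi^M_\eps.\]
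We check in Appendix~\ref{app:per} that
\begin{equation}\label{eq:per}
\limsup_{\eps\downarrow0}\E\Big[|S_1^\eps-\ip{\xi,Q^2}|^2+|S_2^\eps-q(\xi)|^2+\|S_3^\eps-A\xi\|^2\Big]\le Ce^{-M/C}.
\end{equation}
By Fatou's lemma, $(S_1,S_2,S_3)$ is within $g^3$ of $(\ip{\xi,Q^2},q(\xi),A\xi)$ with probability tending to one. We impose this on $\cG$. Then \eqref{eq:exp} follows from \eqref{eq:taylor} with $h=gf$ and from \eqref{eq:qshift}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sharp}}\label{sec:laplace}

We use two small constants $\delta$ and $\eta$, independent of $g$, with $\eta$ much smaller than $\delta$. We set $c=c(\eta)$ as in Lemma~\ref{lem:stab}.

\medskip\noindent\emph{Step 1: a second eigenvalue is negligible.}
Write $g\xi=g\omega+h$ with $\omega\in\cG$ and $\|h\|=\mathsf r$. Let $\cN$ be the number of eigenvalues of $\cH(Q_R,g\xi)$ in $(-\infty,-1]$. If $\mathsf r^2\le2\rho+2c$, Lemma~\ref{lem:stab} gives $\cN\le1$. In general, $\cE_{w,h}(v)\ge\frac14\|v\|_{H^1}^2-\frac94\int|h|v^2$. The Birman--Schwinger principle and Young's inequality then give
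\[\cN\le81\,\big\||h|^{1/2}(1-\Delta)^{-1}|h|^{1/2}\big\|_{\mathrm{HS}}^2\le81\|G\|^2\,\mathsf r^2.\]
By \eqref{eq:borell}, $\E[\cN;\cN\ge2]\le Ce^{-(\rho+c)/g^2}$. It remains to estimate $\P(\cN\ge1)$.

\medskip\noindent\emph{Step 2: locating the well.}
Consider the smooth stationary field $X(z):=g\ip{\xi,V^z}$. Let $\chi$ be the uniform probability density on the unit ball of $\R^d$, and set
\[J(z):=(g\sqrt\nu)^{-d}\,\chi\Big(\frac{\nabla X(z)}{g\sqrt\nu}\Big)\,\big(|\det\nabla^2X(z)|\wedge2\nu^d\big)\,\un_{\{X(z)\ge2\rho-\delta\}}.\]
We claim that
\begin{equation}\label{eq:one}
\int_{Q_{R+2}}J(z)\,dz=1\qquad\text{on }\{\cN\ge1,\ \mathsf r^2\le2\rho+2c\}.
\end{equation}
The function $X_0(z):=\ip{V,V^z}$ vanishes at infinity. It attains its maximum $2\rho$ only at the origin, where its Hessian is $-\nu I$. Fix $r_0\in(0,1)$ such that this Hessian stays within $\nu/100$ of $-\nu I$ on $\{|z|\le r_0\}$. We take $\delta$ so small that $X_0\le2\rho-2\delta$ outside this ball.

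On the event in \eqref{eq:one}, Lemma~\ref{lem:stab} and Proposition~\ref{prop:good}(3) give $y\in Q_R$ with $\|X-X_0^y\|_{C^2(Q_M)}\le C\eta$. Hence $J$ vanishes on $Q_{R+2}$ outside the ball $\{|z-y|\le r_0\}$. On this ball, $X$ is uniformly concave, $\nabla X$ is injective and $|\det\nabla^2X|\le2\nu^d$. Since $|\nabla X(y)|\le C\eta$, each $p$ with $|p|\le g\sqrt\nu$ equals $\nabla X(z)$ for some $z$ with $|z-y|\le C\eta$. At this point $X(z)\ge2\rho-\delta$. The change of variables $p=\nabla X(z)$ proves \eqref{eq:one}.

For a box $B$, let $I(B):=\E[J(0);\lambda_1(B,g\xi)\le-1]$. We have $J\le Cg^{-d}$, so \eqref{eq:one}, \eqref{eq:borell} and stationarity yield
\[\P(\cN\ge1)=\int_{Q_{R+2}}I(Q_R-z)\,dz+O\big(R^dg^{-d}e^{-(\rho+c)/g^2}\big).\]
Since $\theta^5=g^{-1/4}=o(R)$, it suffices to prove that, uniformly over boxes $B\subset Q_{M/2}$,
\begin{equation}\label{eq:goal}
I(B)\le(K_d+o(1))\,g^{1-d}e^{-\rho/g^2},
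\end{equation}
and that the matching lower bound holds whenever $B\supset\{|z|\le2\theta^5\}$.

\medskip\noindent\emph{Step 3: change of measure.}
We replace $\xi$ by $\xi+V/g$ through the Cameron--Martin formula. Put
\[s:=\frac{\ip{\xi,Q^2}}g=\frac{\sqrt{2\rho}\,N_0}g,\qquad N:=(N_1,\dots,N_d).\]
After the shift, $X(0)$ becomes $2\rho-g^2s$ and $\nabla X(0)$ becomes $g\sqrt\nu N$. Therefore
\begin{equation}\label{eq:CM}
(g\sqrt\nu)^de^{\rho/g^2}I(B)=\E\big[e^s\,\chi(N)\,H\,;\ s\le\delta/g^2,\ \mathcal A\big],
\end{equation}
where
\[H:=\big|\det\big(-\nu I+g\ip{\xi,\nabla^2V}\big)\big|\wedge2\nu^d,\qquad \mathcal A:=\{\lambda_1(B,g\xi+V)\le-1\}.\]
The factor $\chi(N)H$ is bounded, and it vanishes unless $|N|\le1$. We assume $|N|\le1$ from now on. The main term of \eqref{eq:CM} will be of order $g$, so contributions of size $o(g)$ may be discarded.

\medskip\noindent\emph{Step 4: uniform integrability.}
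Let $\pi_\perp$ be the orthogonal projection onto $\{e_0,\dots,e_d\}^\perp$, and set
\[D:=\inf\{\|\pi_\perp f\|:f\in L^2,\ \xi-f\in\cG\}.\]
This variable is a function of $\xi-\sum_{j\le d}N_je_j$. Also $D\le\mathsf r/g$, so that $\P(D>r)\le e^{-r^2/2}$.

The region $s<-\theta$ contributes at most $Ce^{-\theta}$ to \eqref{eq:CM}. The region $D>2\sqrt\delta/g$ contributes at most $Ce^{\delta/g^2-2\delta/g^2}$. We may thus assume that
\[-\theta\le s\le\delta/g^2,\qquad D\le2\sqrt\delta/g.\]
Write $\xi=\omega+f$ with $\omega\in\cG$ and $\|\pi_\perp f\|\le D+1$. Proposition~\ref{prop:good}(3) gives $|\ip{f,e_i}|\le C\theta$ for $1\le i\le d$, and $|\ip{f,e_0}|\le C(g|s|+\theta)$. Consequently,
\begin{equation}\label{eq:f}
\|f\|\le D+C(g|s|+\theta),\qquad g(\theta+\|f\|)\le C\sqrt\delta,
\end{equation}
with $C$ independent of $\delta$. For small $\delta$, Lemma~\ref{lem:exp} applies and gives
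\begin{equation}\label{eq:Ss}
g^{-2}S(w,gf)=s-q(\xi)+O\big(g(\theta+\|f\|)^3\big).
\end{equation}
On $\mathcal A$ the left-hand side is non-positive, by Proposition~\ref{prop:good}(2) and Lemma~\ref{lem:S}(2).

Let $a:=\mu_{d+1}/(1-\mu_{d+1})$. By \eqref{eq:mu} we have $a<\frac12$, and \eqref{eq:qshift} gives
\[q(\xi)\le a(D+1)^2+2\theta\|f\|+C\theta^2.\]
We now use \eqref{eq:f}, the bound $g^2s^2\le\delta|s|$, and $2\theta\|f\|\le\sqrt\delta\|f\|^2+\theta^2/\sqrt\delta$. On $\mathcal A$ we obtain
\[s\le(a+C\sqrt\delta)D^2+C\delta|s|+C_\delta\theta^2.\]
We fix $\delta$ small enough for this to imply $s\le a'D^2+C\theta^2$ with some $a'<\frac12$. The region $D>\theta^2$ then contributes at most
\[Ce^{C\theta^2}\,\E\big[e^{a'D^2};D>\theta^2\big]\le Ce^{C\theta^2-(\frac12-a')\theta^4}=o(g).\]
When $D\le\theta^2$, the same inequality gives $s\le\theta^4$. Up to $o(g)$, the right-hand side of \eqref{eq:CM} is therefore equal to
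\[\E\big[e^s\chi(N)H;\mathcal A\cap\mathcal B\big],\qquad \mathcal B:=\{|N|\le1,\ D\le\theta^2,\ -\theta\le s\le\theta^4\}.\]

\medskip\noindent\emph{Step 5: the Gaussian integral.}
On $\mathcal B$ we have $\|f\|\le C\theta^2$. Hence $H=\nu^d+o(1)$, and the error in \eqref{eq:Ss} is $O(g\theta^6)=O(\theta^{-14})$. It follows that
\[\mathcal A\cap\mathcal B\subset\{s\le q(\xi)+\theta^{-1}\}.\]
Suppose now that $B\supset\{|z|\le2\theta^5\}$, and apply Lemma~\ref{lem:S}(3) with $r=\theta^5$ and $\varpi\le Cg\theta^2$. The threshold in that lemma is $O(g^2\theta^{-6})$, so
\[\mathcal B\cap\{s\le q(\xi)-\theta^{-1}\}\subset\mathcal A.\]
The variable $s$ is independent of $(q(\xi),N,D)$. Its density is $(1+o(1))g/\sqrt{4\pi\rho}$, uniformly on $[-\theta,\theta^4]$. Integrating over $s$ first, we find
\begin{align*}
&\E\big[e^s\chi(N);\ \mathcal B,\ s\le q(\xi)\pm\theta^{-1}\big]\\
&\qquad=\frac{(1+o(1))\,g}{\sqrt{4\pi\rho}}\,\E\Big[\chi(N)\big(e^{(q(\xi)\pm\theta^{-1})\wedge\theta^4}-e^{-\theta}\big)_+;\ D\le\theta^2\Big].
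\end{align*}
By dominated convergence, the last expectation tends to $\E[\chi(N)e^{q(\xi)}]$, provided that this quantity is finite. To compute it, use \eqref{eq:mu} to write
\[q(\xi)=-1-\frac d3+\frac{|N|^2}2+\sum_{j>d}\Big(\frac{\mu_j}{1-\mu_j}N_j^2-\mu_j\Big).\]
We have $\E[\chi(N)e^{|N|^2/2}]=(2\pi)^{-d/2}$. Since $a<\frac12$ and $\sum\mu_j^2<\infty$, the exponentials of the partial sums over $j>d$ are bounded in $L^p$ for some $p>1$. Hence
\[\E\big[\chi(N)e^{q(\xi)}\big]=\frac{e^{-1-d/3}}{(2\pi)^{d/2}}\prod_{j>d}\Big(\frac{1-\mu_j}{1-3\mu_j}\Big)^{1/2}e^{-\mu_j}.\]
Inserting this into \eqref{eq:CM} gives \eqref{eq:goal} and the matching lower bound. \qed

\appendix

\section{Renormalisation constants and scaling}\label{app:scale}

We prove Lemma~\ref{lem:scale}, following the scaling argument of \cite[Prop.~2.3]{HL}. The field $\beta^2\xi_\eps(\beta\,\cdot)$ has the law of $g\xi_{\eps/\beta}$, jointly in $\eps$. After dilation, $\beta^2\cH(B,\xi)$ therefore becomes $\cH(B/\beta,g\xi)+\delta_\beta$, where
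\[\delta_\beta:=\lim_{\eps\downarrow0}\big(\beta^2C_\eps(1)-C_{\eps/\beta}(g)\big).\]
The expansion of $G$ at the origin gives $c_\eps=\frac1{2\pi}\log\eps^{-1}+\mathrm{const}+o(1)$ for $d=2$, and $c_\eps=\mathrm{const}\cdot\eps^{-1}-\frac1{4\pi}+o(1)$ for $d=3$. With \eqref{eq:const}, we see that $\delta_\beta$ is continuous in $\beta$ and that
\[\delta_\beta=\frac{\beta^2}{2\pi}\log\beta^{-1}\quad(d=2),\qquad \delta_\beta=\frac\beta{4\pi}+O(\beta^2\log\beta^{-1})\quad(d=3).\]
The term $\beta/(4\pi)$ is not recorded in \cite{HL}, where only $\delta_\beta\to0$ is needed. Here it affects the constant.

For large $x$, choose a small $\beta$ with $\beta^2x+\delta_\beta=1$. This gives the identity in law. Moreover,
\[g^{-2}=\beta^{-2}=x+\frac{\log x}{4\pi}+o(1)\quad(d=2),\qquad g^{-2}=\beta^{-1}=\sqrt x+\frac1{8\pi}+o(1)\quad(d=3).\]
Finally, $\beta^{-d}g^{1-d}$ is equivalent to $x^{3/2}$ for $d=2$ and to $x^2$ for $d=3$. This proves the formula for $\fn(x)$.

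\section{Proof of the periodisation estimate}\label{app:per}

We prove \eqref{eq:per}. The kernel $T(z,z')=Q(z)G(z-z')Q(z')$ has $L^2$ norm at most $Ce^{-|i|-|j|}$ on $(i+Q_1)\times(j+Q_1)$, for $i,j\in\Z^d$. Testing against $\xi^M_\eps$ amounts to testing against $\xi$ after mollifying, periodising and restricting to $Q_M$. Apply these operations to $Q^2$, or to one or both variables of $T$. As $\eps\downarrow0$, they change the function by $O(e^{-M/C})$ in $L^2$.

By the Wiener isometry and the equivalence of Gaussian moments, the three quantities
\[\ip{\xi^M_\eps,Q^2},\qquad T\xi^M_\eps\in L^2(\R^d),\qquad \ip{\xi^M_\eps,T\xi^M_\eps}-\E\ip{\xi^M_\eps,T\xi^M_\eps}\]
are therefore, as $\eps\downarrow0$, within $O(e^{-M/C})$ in $L^4(\P)$ of
\[\ip{\xi,Q^2},\qquad T\xi=\sum_{j\ge0}\mu_jN_je_j,\qquad \sum_{j\ge0}\mu_j(N_j^2-1).\]
The mean which we subtracted is
\[\E\ip{\xi^M_\eps,T\xi^M_\eps}=\sum_{j\in M\Z^d}\int G(z)\,(Q*Q)(z)\,\varrho_\eps^{*2}(z-j)\,dz.\]
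Since $(Q*Q)(z)=\|Q\|^2+O(|z|^2)$, the term $j=0$ equals $c_\eps\|Q\|^2+o(1)$. The other terms add up to $O(e^{-M/C})$. The estimate now follows from \eqref{eq:A} and the identities
\[A\xi=T\xi+T\Lambda T\xi,\qquad q(\xi)=\sum_{j\ge0}\mu_j(N_j^2-1)+\ip{T\xi,\Lambda T\xi}.\]

\end{document}
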